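\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\PW}{\mathrm{PW}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Delsarte's Two-Radius Conjecture]{Delsarte's Two-Radius Conjecture on Euclidean and Rank One Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Euclidean space of dimension at least two, or a noncompact symmetric space of rank one. We prove that a continuous function on $X$ which has the mean value property for two distinct radii is harmonic. No pair of radii is exceptional. For Euclidean spaces this was conjectured by Delsarte. The same holds for averages over balls.
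\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be $\rr^n$ with $n\ge2$, or a rank one symmetric space of the noncompact type. For $r>0$ consider the mean value operator
\begin{equation*}
M^rf(x)=\frac1{|S_r(x)|}\int_{S_r(x)}f ,
\end{equation*}
where $S_r(x)$ is the sphere with center $x$ and radius $r$. A harmonic function is fixed by every $M^r$, while each single $M^r$ fixes many other functions. We will show that for \emph{any} $r_1\ne r_2$ the equations
$$
M^{r_1}f=f,\qquad M^{r_2}f=f
$$
force $f$ to be harmonic. There is no growth condition on $f$. More precisely, we will construct compactly supported radial distributions $T_1,T_2$ for which
\begin{equation}\label{E:intro}
\Delta f=(M^{r_1}f-f)*T_1+(M^{r_2}f-f)*T_2
\end{equation}
for all $f$. The restriction $n\geq2$ is necessary, as $\cos2\pi x$ and the radii $1$ and $2$ show.

The two-radius theorem goes back to Delsarte (\cite{D58}; see also \cite{DL} and \cite{Fl}). He proved it on $\rr^n$ under the condition that $r_1/r_2$ is not a quotient of two nonzero solutions of
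$$
\Gamma(n/2)\,(2/z)^{n/2-1}J_{n/2-1}(z)=1 .
$$
He showed that only finitely many ratios are excluded for each $n\ge2$, and that none is excluded for $n=3$. His conjecture is that none is ever excluded. It is recorded as an open problem in the surveys \cite{Za} and \cite{NV}, and we know of no earlier proof. The theorem was carried over to rank one spaces by Berenstein and Zalcman \cite{BZ} and to Damek--Ricci spaces by Peyerimhoff and Samiou \cite{PS}, again under a condition on the radii. Our results remove this condition on all of these spaces.

We follow the approach of Christensen, Gonzalez and Kakehi \cite{CGK} to the surjectivity of mean value operators. They move the convolution to Euclidean space by the Abel transform, divide there by a slowly decreasing function, and return by the Paley--Wiener theorem. Applied to a pair of operators, this reduces \eqref{E:intro} to the statement that two entire functions have no common zero. Reductions of this kind are known, and identities like \eqref{E:intro} have been obtained before with the absence of common zeros as a hypothesis (see \cite{BTY} and \cite{BG}).

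The new point is that the hypothesis always holds. We prove that a nonconstant spherical function, with any complex eigenvalue, has absolute value $1$ at no more than one positive radius. The proof rests on two energy identities. They are in the spirit of the Sonin--P\'olya argument for successive maxima, and of the multiplier identities for complex frequencies in \cite{IS} and \cite{FKV}.

\section{Slow Decrease and Division}

For $r\ge0$ let $\PW_r$ be the space of entire functions $F$ on $\cc$ such that
$$
|F(\lambda)|\le C(1+|\lambda|)^Ne^{r|\im\lambda|}
$$
for some $C$ and $N$. These are the Fourier transforms of the distributions supported in $[-r,r]$. Let $\PW$ be the union of the $\PW_r$.

\begin{definition}
A function $F\in\PW$ is \emph{slowly decreasing} if for some $A>0$ and all $\xi\in\rr$,
$$
\sup\{|F(\lambda)|:|\lambda-\xi|\le A\log(2+|\xi|)\}\ge(A+|\xi|)^{-A}.
$$
\end{definition}

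\begin{theorem}[Ehrenpreis \cite{Eh}; see \cite{Ho2}, Theorem 16.3.10]\label{T:division}
If $F,H\in\PW$, $F$ is slowly decreasing and $H/F$ is entire, then $H/F\in\PW$.
\end{theorem}

We need the following consequence for a pair of functions. The interpolation series in its proof is a standard device (compare \cite{BTY}).

\begin{proposition}\label{T:bezout}
Let $F_1\in\PW_{r_1}$ and $F_2\in\PW_{r_2}$ be even functions without common zeros. Assume that
\begin{enumerate}
\item[(i)] $F_2$ is slowly decreasing, and $F_2\notin\PW_r$ for $r<r_2$;
\item[(ii)] there are $c,\varrho>0$ and an integer $k\geq0$ such that $|F_1(\zeta)F_2'(\zeta)|\ge c|\zeta|^{-k}$ at every zero $\zeta$ of $F_2$ with $|\zeta|>\varrho$.
\end{enumerate}
Then there are even functions $G_1\in\PW_{r_2}$ and $G_2\in\PW_{r_1}$ with $G_1F_1+G_2F_2=1$.
\end{proposition}

\begin{proof}
Let $q$ be the monic polynomial whose zeros are those of $F_2$ in $|\zeta|\le\varrho$, with multiplicities. The entire function $F_1F_2/q$ does not vanish at these points. Hence there is a polynomial $p$ for which $1-pF_1F_2/q$ is divisible by $q$. Put
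$$
G_1(\lambda)=\frac{p(\lambda)F_2(\lambda)}{q(\lambda)}
+\sum_{\substack{F_2(\zeta)=0\\|\zeta|>\varrho}}
\frac{(\lambda/\zeta)^{k+2}}{F_1(\zeta)F_2'(\zeta)}\cdot\frac{F_2(\lambda)}{\lambda-\zeta}.
$$
By the maximum principle on $|\lambda-\zeta|\le1$, the functions $F_2(\lambda)/(\lambda-\zeta)$ satisfy a $\PW_{r_2}$ estimate uniformly in $\zeta$. Also $\sum|\zeta|^{-2}<\infty$, since $F_2$ has exponential type. So the series converges and $G_1\in\PW_{r_2}$.

By construction $1-G_1F_1$ vanishes at each zero of $F_2$, to at least the same order. This remains true when $G_1$ is replaced by its even part. Then $G_2=(1-G_1F_1)/F_2$ is even and entire, and $G_2\in\PW$ by Theorem \ref{T:division}.

Finally, the support of the even distribution with transform $F_2$ has convex hull $[-r_2,r_2]$, and $G_2F_2\in\PW_{r_1+r_2}$. Convex hulls of supports add under convolution (\cite{Ho1}, Theorem 4.3.3), so $G_2\in\PW_{r_1}$.
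\end{proof}

\section{Rank One Spaces: Preliminaries and Notation}

Let $n=\dim X\geq2$ and fix an origin $o\in X$. Our statements are not affected by scaling the metric. We may therefore assume that the area of $S_r(o)$ is a constant multiple of
\begin{equation}\label{E:theta}
\theta(r)=r^{a}\quad(X=\rr^n),\qquad\theta(r)=\sinh^ar\,\cosh^br\quad(X\text{ of rank one}).
\end{equation}
Here $a=n-1$, and $b$, the multiplicity of the double root, satisfies $0\le b<a$. Put $\rho=0$ in the first case and $\rho=(a+b)/2$ in the second. Throughout, we write
$$
m=\theta'/\theta,\qquad V(r)=\int_0^r\theta(t)\,dt .
$$
Note that $m>0$ and $m'<0$ on $(0,\infty)$.

For $\mu\in\cc$, the radial eigenfunction of $\Delta$ with eigenvalue $\mu$ and value $1$ at $o$ is given by the solution of
\begin{equation}\label{E:ode}
\varphi''+m\varphi'=\mu\varphi,\qquad\varphi(0)=1,\quad\varphi'(0)=0 .
\end{equation}
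It depends holomorphically on $\mu$. When $\mu=-(\lambda^2+\rho^2)$ it is the \emph{spherical function} $\varphi_\lambda$.

Let $\sigma_r$ be the uniform probability measure on $S_r(o)$ and let $\delta$ be the point mass at $o$. Then $M^rf=f*\sigma_r$, which makes sense for every distribution $f$ on $X$.

\section{The Spherical and Abel Transforms}

The spherical transform of a compactly supported radial distribution $T$ is $\widetilde T(\lambda)=T(\varphi_\lambda)$. It takes convolutions to products, and
$$
\widetilde\sigma_r(\lambda)=\varphi_\lambda(r),\qquad(\Delta\delta)^\sim(\lambda)=-(\lambda^2+\rho^2).
$$
The following theorem is classical for $\rr^n$. For symmetric spaces it is the radial case of \cite{GASS}, Ch.~III, Corollary 5.9.

\begin{theorem}\label{T:PW}
The spherical transform maps the radial distributions supported in the closed ball $\overline B_r(o)$ bijectively onto the even functions in $\PW_r$.
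\end{theorem}

The distribution on $\rr$ whose Fourier transform is $\widetilde T$ is the \emph{Abel transform} of $T$. For $T=\sigma_r$ it is a function of the following form:
\begin{equation}\label{E:abel}
\varphi_\lambda(r)=\int_{-r}^re^{i\lambda s}(r^2-s^2)^{\nu-1}A_r(s)\,ds,\qquad\nu=a/2>0 .
\end{equation}
Here $A_r$ is even and real analytic near $[-r,r]$, and $A_r(r)>0$. For $\rr^n$ this is Poisson's integral, and $A_r$ is constant. For the weights $\sinh^a r\cosh^b r$ it is Koornwinder's formula (\cite{Ko}; see also \cite{CGK}, \S9), in which $(r^2-s^2)^{\nu-1}A_r(s)$ is a positive multiple of
$$
(\cosh r-\cosh s)^{\nu-1}\;{}_2F_1\Bigl(1-\frac b2,\frac b2;\nu;\frac{\cosh r-\cosh s}{2\cosh r}\Bigr).
$$

\begin{lemma}\label{T:asymp}
For each $r>0$ there is $c_r>0$ such that, as $|\lambda|\to\infty$ with $|\arg\lambda|\le3\pi/4$,
$$
\varphi_\lambda(r)=c_r\lambda^{-\nu}\Bigl(\cos(\lambda r-\nu\pi/2)+O\bigl(|\lambda|^{-1}e^{r|\im\lambda|}\bigr)\Bigr).
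$$
\end{lemma}

We derive this from \eqref{E:abel} in Appendix A.

\section{A Template for Two-Radius Theorems}

For given radii $r_1,r_2$ put
\begin{equation}\label{E:F}
F_j(\lambda)=\frac{1-\varphi_\lambda(r_j)}{\lambda^2+\rho^2}\qquad(j=1,2).
\end{equation}
The solution of \eqref{E:ode} equals $1+\mu\int_0^rV/\theta\,dt+O(\mu^2)$ as $\mu\to0$. So $F_j$ is an even element of $\PW_{r_j}$, and $F_j(\pm i\rho)>0$.

\begin{theorem}\label{T:template}
Let $0<r_1<r_2$. Suppose that for no $\mu\neq0$ does the solution of \eqref{E:ode} satisfy $\varphi(r_1)=\varphi(r_2)=1$. Then there are radial distributions $T_1$ and $T_2$, supported in $\overline B_{r_2}(o)$ and $\overline B_{r_1}(o)$ respectively, such that
\begin{equation}\label{E:identity}
\Delta\delta=(\sigma_{r_1}-\delta)*T_1+(\sigma_{r_2}-\delta)*T_2 .
\end{equation}
\end{theorem}

\begin{proof}
By hypothesis, $F_1$ and $F_2$ have no common zero. We check the other conditions of Proposition \ref{T:bezout} with Lemma \ref{T:asymp}.

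On the real axis $\varphi_\lambda(r_2)\to0$, so $\lambda^2F_2(\lambda)\to1$ and $F_2$ is slowly decreasing. For large $t>0$ we have $|F_2(it)|\ge c\,t^{-\nu-2}e^{r_2t}$. This gives (i).

Next let $\zeta\to\infty$ through zeros of $F_2$. By evenness we may assume $\re\zeta\ge0$. From $\varphi_\zeta(r_2)=1$ we get $|\im\zeta|\to\infty$. One of the two exponentials in the cosine then dominates, so $|\zeta|^{-\nu}e^{r_2|\im\zeta|}$ is bounded. Hence
$$
\varphi_\zeta(r_1)=O\bigl(e^{-(r_2-r_1)|\im\zeta|}\bigr)\to0,
$$
and $\zeta^2F_1(\zeta)\to1$. For the same reason $\varphi_{\zeta+z}(r_2)-e^{\mp ir_2z}\to0$ uniformly for $|z|\le1$, where $\pm$ is the sign of $\im\zeta$. Cauchy's formula gives $|\zeta^2F_2'(\zeta)|\to r_2$. So (ii) holds with $k=4$.

Take $G_1,G_2$ from Proposition \ref{T:bezout}, and use Theorem \ref{T:PW} to define $T_j$ by $\widetilde T_j=G_j$. Multiplying $1=G_1F_1+G_2F_2$ by $-(\lambda^2+\rho^2)$ gives the spherical transform of \eqref{E:identity}.
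\end{proof}

\section{Peaks of Spherical Functions}

We now turn to the hypothesis of Theorem \ref{T:template}. In this section $\theta$ is any weight of the form
\begin{equation}\label{E:weight}
\theta(r)=r^a\theta_0(r),\qquad a\ge1,\quad\theta_0\text{ positive, even and real analytic on }\rr,
\end{equation}
for which $m>0$ and $m'<0$. We fix $\mu\ne0$, let $\varphi$ solve \eqref{E:ode}, and put
$$
y=|\varphi|^2,\qquad P=\re(\varphi'\overline\varphi)=y'/2,\qquad J=\im(\varphi'\overline\varphi).
$$
Integrating $(\theta\varphi'\overline\varphi)'=\theta(|\varphi'|^2+\mu y)$ gives
\begin{equation}\label{E:green}
\theta P=\int_0^r\theta\,(|\varphi'|^2+y\re\mu)\,dt,\qquad\theta J=\im\mu\int_0^r\theta y\,dt .
\end{equation}

\begin{definition}
A point $r_0>0$ is a \emph{peak} if $y$ has a local maximum at $r_0$ and $y\le y(r_0)$ on $[0,r_0]$. We then write $y_0=y(r_0)$, so that $y_0\ge1$.
\end{definition}

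\begin{lemma}\label{T:nopeak}
If there is no peak, then $|\varphi(r)|=1$ for at most one $r>0$.
\end{lemma}

\begin{proof}
Suppose $y(s)=y(t)=1$ with $0<s<t$. Since also $y(0)=1$, the maximum of $y$ on $[0,t]$ is attained at an interior point. That point is a peak.
\end{proof}

If $\re\mu\ge0$, then $P>0$ by \eqref{E:green} and there is no peak. Replacing $\varphi$ by $\overline\varphi$ if necessary, we assume from now on that
$$
\mu=-\kappa^2+i\kappa\gamma,\qquad\kappa>0,\quad\gamma\ge0 .
$$
The function $y$ is real analytic and $y''(0)<0$, so $y$ is not constant on any interval. By \eqref{E:ode},
\begin{equation}\label{E:system}
\begin{gathered}
P'=|\varphi'|^2-\kappa^2y-mP,\qquad J'=\kappa\gamma y-mJ,\\
(|\varphi'|^2+\kappa^2y)'=-2m|\varphi'|^2+2\kappa\gamma J .
\end{gathered}
\end{equation}
At a peak $r_0$ we will use integration by parts in the form
\begin{equation}\label{E:parts}
\int_s^{r_0}wy'\,dr=w(s)\bigl(y_0-y(s)\bigr)+\int_s^{r_0}w'\,(y_0-y)\,dr .
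\end{equation}

Our first identity governs small radii.

\begin{lemma}\label{T:first}
Let $\Psi=\theta\varphi'-i\kappa\gamma V\varphi$ and $w_0=\theta^2-\gamma^2V^2$. Then
\begin{equation}\label{E:first}
(|\Psi|^2)'=-\kappa^2w_0\,y' .
\end{equation}
If $r_0$ is a peak, then $\theta'<\gamma^2V$ somewhere in $(0,r_0)$. In particular $\gamma>0$, and $m(R)=\gamma$ for exactly one $R\in(0,r_0)$.
\end{lemma}

\begin{proof}
We have $\Psi'=-\kappa^2\theta\varphi-i\kappa\gamma V\varphi'$. Therefore $\re(\overline\Psi\Psi')=-\kappa^2w_0P$, which is \eqref{E:first}.

Now $w_0(0)=0$, and $w_0'=2\theta(\theta'-\gamma^2V)$ is positive near $0$. If $w_0'\ge0$ on $(0,r_0)$, then \eqref{E:first} and \eqref{E:parts} give
$$
|\Psi(r_0)|^2=-\kappa^2\int_0^{r_0}w_0'\,(y_0-y)\,dr<0,
$$
which is absurd. Finally, since $m$ decreases and $\theta(r)=\int_0^rm\theta\,dt$,
\begin{equation}\label{E:logconc}
\theta>mV,\qquad\theta'>m^2V .
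\end{equation}
So $m<\gamma$ somewhere in $(0,r_0)$, while $m(r)\to\infty$ as $r\to0$.
\end{proof}

The second identity is adapted to large radii.

\begin{lemma}\label{T:second}
Let $r_0$ be a peak. Let $g$ be a positive solution of $g''=\gamma^2g$, and put $w=\theta\,(\gamma^2g-(mg)')$. Then
\begin{equation}\label{E:second}
\int_0^{r_0}wy'\,dr+2\kappa^2y_0\Bigl[\frac\theta g\Bigl(g^2-\frac{g'^2}{\gamma^2}\Bigr)\Bigr](r_0)\le0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider
$$
H=\theta\Bigl(g\,(|\varphi'|^2+\kappa^2y)-\frac{2\kappa g'}\gamma\,J+(mg-g')P\Bigr).
$$
When we differentiate using \eqref{E:system}, the terms containing $|\varphi'|^2$, $y$ and $J$ cancel, leaving $H'=-wP$. Since $H\to0$ as $r\to0$, we obtain $2H(r_0)=-\int_0^{r_0}wy'\,dr$. At $r_0$ we have $P=0$, and completing the square gives
\[
H=\theta g\,\Bigl|\varphi'-\frac{i\kappa g'}{\gamma g}\,\varphi\Bigr|^2+\kappa^2y_0\,\frac\theta g\Bigl(g^2-\frac{g'^2}{\gamma^2}\Bigr).\qedhere
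\]
\end{proof}

\section{The Case of Dimension at Least Three}

\begin{theorem}\label{T:high}
Let $\theta$ be as in \eqref{E:weight} with $a\ge2$. Suppose that $Q=m^2+2m'$ is nonnegative and nonincreasing on $(0,\infty)$. Then for $\mu\ne0$ there is no peak.
\end{theorem}

\begin{proof}
Since $(\sqrt\theta)''=Q\sqrt\theta/4\ge0$, we have $m>0$. Since $(\theta m')'=\theta Q'/2\le0$ and $m'<0$ near $0$, we have $m'<0$ everywhere. So the previous section applies.

Suppose that $r_0$ is a peak, and let $R<r_0$ be as in Lemma \ref{T:first}. Take $g=e^{\gamma r}$ in Lemma \ref{T:second}. Then
\begin{equation}\label{E:neg}
\int_0^{r_0}wy'\,dr\le0,
\end{equation}
where
\begin{align*}
w&=\theta e^{\gamma r}(\gamma^2-\gamma m-m'),\\
w'&=\theta e^{\gamma r}\bigl(\gamma(\gamma^2-m^2)-2\gamma m'-Q'/2\bigr).
\end{align*}
Thus $w(R)>0$, and $w'>0$ on $[R,\infty)$. Moreover $w$ is bounded near $0$, because $a\geq2$. Put $Y=w(R)-w$. By \eqref{E:parts},
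\begin{equation}\label{E:split}
\int_0^{r_0}wy'\,dr=-\int_0^RYy'\,dr+w(R)(y_0-1)+\int_R^{r_0}w'\,(y_0-y)\,dr .
\end{equation}
The second term on the right is nonnegative and the third is positive. To contradict \eqref{E:neg} it is enough to prove that
\begin{equation}\label{E:goal}
\int_0^RYy'\,dr\le0 .
\end{equation}
We will deduce this from \eqref{E:first}, by showing that $Y/w_0$ is nonincreasing on $(0,R]$. On this interval $m\ge\gamma$.

First, \eqref{E:logconc} gives $\theta>\gamma V$. Hence $w_0>0$ and
$$
w_0'\ge2\gamma\theta\,(\theta-\gamma V)\ge\gamma(\theta+\gamma V)(\theta-\gamma V)=\gamma w_0 .
$$
So $e^{-\gamma r}w_0$ is positive and nondecreasing.

Second, put $\Phi=\theta e^{\gamma r}\bigl(m(m-\gamma)-m'\bigr)$. Then $\Phi(R)=w(R)$, and
$$
\Phi'=\theta e^{\gamma r}\bigl((m-\gamma)(Q+\gamma m)-Q'/2\bigr)\ge0\qquad\text{on }(0,R].
$$
Consequently
$$
\gamma w-w'=\theta e^{\gamma r}\bigl(\gamma m(m-\gamma)+\gamma m'+Q'/2\bigr)\le\gamma\Phi\le\gamma w(R).
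$$
This says that $e^{-\gamma r}Y$ is nonincreasing on $(0,R]$. It vanishes at $R$, so it is also nonnegative.

It follows that $(Y/w_0)'\le0$. By \eqref{E:first},
$$
\kappa^2\int_0^RYy'\,dr=-\int_0^R\frac Y{w_0}\,(|\Psi|^2)'\,dr=\int_0^R\Bigl(\frac Y{w_0}\Bigr)'|\Psi|^2\,dr\le0 .
$$
There are no boundary terms, since $Y(R)=0$ and $|\Psi|^2/w_0=O(r^2)$ at $0$. This proves \eqref{E:goal}.
\end{proof}

\begin{corollary}\label{T:highcor}
Let $\theta$ be one of the weights \eqref{E:theta}, with $a\ge2$ and $0\le b\le a$. Then for $\mu\ne0$ there is no peak.
\end{corollary}

\begin{proof}
In the two cases we have, respectively,
$$
Q=\frac{a(a-2)}{r^2},\qquad Q=(a+b)^2+\frac{a(a-2)}{\sinh^2r}-\frac{b(b-2)}{\cosh^2r}.
$$
Since $a(a-2)\ge\max(0,b(b-2))$ and $\cosh r/\sinh^3r>\sinh r/\cosh^3r$, both functions are nonincreasing. Their limits at infinity are nonnegative.
\end{proof}

\section{The Case of Dimension Two}

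For the Euclidean and hyperbolic planes $Q$ is increasing, and the function $w$ is singular at the origin. We will compensate for the singularity with the second term of \eqref{E:second}.

\begin{theorem}\label{T:two}
Let $\theta(r)=r$ or $\theta(r)=\sinh r$. Then for $\mu\ne0$ there is no peak.
\end{theorem}

\begin{proof}
Suppose that there is a peak. By Lemma \ref{T:first}, $\gamma>\lim_{r\to\infty}m(r)$. Replace $\varphi(r)$ by $\varphi(r/\gamma)$ and $\theta(r)$ by $\gamma\theta(r/\gamma)$. This reduces us to
$$
\gamma=1,\qquad\theta(r)=\frac{\sinh hr}h,\qquad0\le h<1,
$$
with $\theta(r)=r$ if $h=0$. Let $r_0$ be the peak. For this weight
\begin{equation}\label{E:rel}
\theta'=1+h^2V,\qquad\theta^2=V(1+\theta')=2V+h^2V^2,\qquad m'=-\theta^{-2}.
\end{equation}
Define
\begin{equation}\label{E:UEZ}
U=(1-h^2)V,\qquad E(r)=\frac{\cosh r}{\theta(r)},\qquad Z(r)=\int_0^r\sinh t\;U'(t)\,dt,
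\end{equation}
and define $t_1$ by $U(t_1)=1$. Since $\theta'-V=1-U$, Lemma \ref{T:first} shows that $r_0>t_1$. Also
\begin{equation}\label{E:Eprime}
-\theta^2E'=1-\int_0^r\cosh t\;U'(t)\,dt\le1-U .
\end{equation}
So there is $t_0<t_1$ such that $E$ decreases on $(0,t_0]$ and increases on $[t_0,\infty)$.

Take $g=\cosh r$ in Lemma \ref{T:second}. Then $w=\theta\cosh r-\theta'\sinh r+E=Z+E$. Put
$$
I=\int_0^{r_0}Z'\,(1-y/y_0)\,dr>0 .
$$
By \eqref{E:second} and \eqref{E:parts},
\begin{equation}\label{E:two1}
y_0\Bigl(\frac{2\kappa^2}{E(r_0)}+I\Bigr)\le-\int_0^{r_0}Ey'\,dr .
\end{equation}

We estimate the right hand side. By \eqref{E:parts}, $\int_{t_0}^{r_0}Ey'\,dr\ge E(t_0)(1-y(t_0))$. Integrating by parts on $(0,t_0)$ as well, we find
$$
-\int_0^{r_0}Ey'\,dr\le\int_0^{t_0}(-E')(1-y)\,dr .
$$
On $(0,r_0)$, \eqref{E:green} and \eqref{E:rel} give $y'\ge-2\kappa^2y_0V/\theta\ge-\kappa^2y_0\theta$. Hence $1-y\le y_0\min(1,\kappa^2V)$. With \eqref{E:Eprime}, inequality \eqref{E:two1} becomes
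\begin{equation}\label{E:two2}
\frac{2\kappa^2}{E(r_0)}+I\le\int_0^{t_1}(1-U)\,\frac{\min(1,\kappa^2V)}{\theta^2}\,dr .
\end{equation}
We use this in two ways.

Since $\theta\ge r$ and $\theta^2\ge2V$, the integral in \eqref{E:two2} is at most $\int_0^\infty\min(r^{-2},\kappa^2/2)\,dr=\sqrt2\,\kappa$. The left hand side is at least $2\kappa\sqrt{2I/E(r_0)}$. Therefore
\begin{equation}\label{E:A}
4I\le E(r_0).
\end{equation}

Next put $v=V/\theta$ and $d=2-h^2\in(1,2]$. By \eqref{E:rel},
$$
v'=V/\theta^2,\qquad U\ge2(d-1)v^2,\qquad v(t_1)=d^{-1/2}.
$$
So the integral in \eqref{E:two2} is at most
$$
\kappa^2\int_0^{d^{-1/2}}\bigl(1-2(d-1)v^2\bigr)\,dv=\kappa^2\,\frac{d+2}{3d^{3/2}}\le\frac{\kappa^2}d ,
$$
the last step because $(\sqrt d-1)(\sqrt d-2)\le0$. Therefore
\begin{equation}\label{E:B}
E(r_0)>4-2h^2 .
\end{equation}

In Appendix B we prove the following fact about the elementary functions \eqref{E:UEZ}.

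\begin{lemma}\label{T:elem}
Suppose that $r>t_1$ and $E(r)>4-2h^2$. Then $V(r)>\theta(r)$, and the number $\xi\in(0,r)$ defined by $V(\xi)=V(r)-\theta(r)$ satisfies $4Z(\xi)>E(r)$.
\end{lemma}

By \eqref{E:B} the lemma applies to $r=r_0$. To finish, we show that $I\ge Z(\xi)$. At $r_0$ we have $P=0$ and $P'\le0$. Thus $J^2/y_0=|\varphi'|^2\le\kappa^2y_0$ by \eqref{E:system}, and \eqref{E:green} gives $\int_0^{r_0}\theta y\,dr\le\theta(r_0)y_0$. In terms of $u=1-y/y_0$ this reads
$$
\int_0^{r_0}u\,U'\,dr\ge U(\xi).
$$
Let $\chi$ be the indicator function of $[0,\xi]$. Since $0\le u\le1$, the functions $u-\chi$ and $\sinh r-\sinh\xi$ never have opposite signs. Hence
$$
I-Z(\xi)=\int_0^{r_0}(u-\chi)\sinh r\;U'\,dr\ge\sinh\xi\int_0^{r_0}(u-\chi)\,U'\,dr\ge0 .
$$
So $4I>E(r_0)$, contradicting \eqref{E:A}.
\end{proof}

\section{The Two-Radius Theorem}

We can now collect our results.

\begin{theorem}\label{T:main}
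Let $X$ be $\rr^n$ with $n\ge2$ or a noncompact symmetric space of rank one, and let $r_1\neq r_2$ be any two positive numbers.
\begin{enumerate}
\item[(i)] A nonconstant spherical function has absolute value $1$ at no more than one positive radius.
\item[(ii)] The identity \eqref{E:identity} holds with radial distributions $T_1$ supported in $\overline B_{r_2}(o)$ and $T_2$ supported in $\overline B_{r_1}(o)$.
\item[(iii)] Every continuous function or distribution $f$ on $X$ with $M^{r_1}f=M^{r_2}f=f$ is harmonic.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) follows from Lemma \ref{T:nopeak}, by Corollary \ref{T:highcor} if $n\ge3$ and by Theorem \ref{T:two} if $n=2$. It implies the hypothesis of Theorem \ref{T:template}, which gives (ii). Convolving $f$ with \eqref{E:identity} yields \eqref{E:intro}. So in (iii) we have $\Delta f=0$ as a distribution, and $f$ is harmonic by elliptic regularity.
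\end{proof}

The bounds on the supports give a local statement.

\begin{corollary}
Let $f$ be continuous on an open set $\Omega\subset X$. Suppose that $M^{r_j}f(x)=f(x)$ whenever $\overline B_{r_j}(x)\subset\Omega$, for $j=1,2$. Then $f$ is harmonic on $\{x:\overline B_{r_1+r_2}(x)\subset\Omega\}$.
\end{corollary}

\begin{proof}
On this open set \eqref{E:intro} is valid, and both terms on its right hand side vanish.
\end{proof}

\begin{remark}
After scaling, the volume density of a Damek--Ricci space is $\sinh^ar\cosh^br$ with $a\ge2$ and $0\le b\le a$. Peyerimhoff and Samiou \cite{PS} proved that a continuous function on such a space with $M^{r_1}f=M^{r_2}f=f$ is harmonic, provided that $\varphi(r_1)=\varphi(r_2)=1$ has no solution with $\mu\ne0$. By Corollary \ref{T:highcor} and Lemma \ref{T:nopeak} this holds for all $r_1\ne r_2$. So Theorem \ref{T:main}(iii) is true for continuous functions on every Damek--Ricci space.
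\end{remark}

\subsection{Averages over balls}
The same method applies when spheres are replaced by balls.

\begin{theorem}
Parts \textup{(ii)} and \textup{(iii)} of Theorem \ref{T:main} remain true if $\sigma_r$ is the uniform probability measure on $B_r(o)$ and $M^r$ is the corresponding average.
\end{theorem}

\begin{proof}
The spherical transform of this measure is
$$
\psi(r)=\frac1{V(r)}\int_0^r\theta\varphi\,dt .
$$
From $(V\psi)'=\theta\varphi$ and $\theta\varphi'=\mu V\psi$ we see that $\psi$ solves \eqref{E:ode} for the weight $\widehat\theta=V^2/\theta$. This weight has the form \eqref{E:weight} with exponent $n+1\ge3$. Its logarithmic derivative $\widehat m=2\theta/V-m$ satisfies
$$
\widehat m^2+2\widehat m'=m^2-2m' .
$$
For the weights \eqref{E:theta} we have $m>0$, $m'<0$ and $m''>0$, so the right hand side is positive and decreasing. By Theorem \ref{T:high} and Lemma \ref{T:nopeak}, $\psi(r_1)=\psi(r_2)=1$ is impossible for $\mu\ne0$.

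On $\rr^n$, $\psi$ is the spherical function of $\rr^{n+2}$. In rank one, the differentiation formula for Jacobi functions \cite{Ko} is $\varphi_\lambda'=(\mu/n)\sinh r\cosh r\,\varphi^+_\lambda$, where $\varphi_\lambda^+$ belongs to the weight $\sinh^{a+2}r\cosh^{b+2}r$. So $\psi=\theta\varphi'/(\mu V)$ is $\varphi_\lambda^+(r)$ times a positive factor independent of $\lambda$. In both cases $\psi$ has a representation \eqref{E:abel} with $\nu+1$ in place of $\nu$. Lemma \ref{T:asymp} and the proof of Theorem \ref{T:template} now apply without change.
\end{proof}

\section{Appendix A: Bessel Asymptotics}

We prove Lemma \ref{T:asymp}. The argument is that of \cite{CGK}, Appendix A, carried out for complex $\lambda$. Since $A_r$ is even and analytic, for each $N$ we can write
$$
A_r(s)=\sum_{j<N}a_j(r^2-s^2)^j+(r^2-s^2)^NB_N(s),
$$
with $a_0=A_r(r)>0$ and $B_N$ smooth on $[-r,r]$. For $\tau>0$ we have
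$$
\int_{-r}^re^{i\lambda s}(r^2-s^2)^{\tau-1}\,ds=\sqrt\pi\,\Gamma(\tau)\Bigl(\frac{2r}\lambda\Bigr)^{\tau-1/2}J_{\tau-1/2}(\lambda r).
$$
For large $z$ with $|\arg z|\le3\pi/4$,
$$
J_{\tau-1/2}(z)=\sqrt{\frac2{\pi z}}\,\Bigl(\cos(z-\tau\pi/2)+O\bigl(|z|^{-1}e^{|\im z|}\bigr)\Bigr).
$$
So the term $j=0$ contributes to \eqref{E:abel} the expression in the lemma, and the terms $j\ge1$ contribute $O(|\lambda|^{-\nu-1}e^{r|\im\lambda|})$.

Fix an integer $k\ge\nu+1$. For large $N$ the function $(r^2-s^2)^{\nu-1+N}B_N(s)$, extended by zero, is of class $C^k$ on $\rr$. After $k$ integrations by parts its contribution is $O(|\lambda|^{-k}e^{r|\im\lambda|})$. This proves the lemma.

\section{Appendix B: An Elementary Inequality}

We prove Lemma \ref{T:elem}, in the notation of \eqref{E:rel} and \eqref{E:UEZ}. Recall that $E$ increases on $[t_1,\infty)$. On this interval $\theta'\le V$, so $m<1$ by \eqref{E:logconc}. Put
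$$
W=(1-h^2)(V-\theta),\qquad\text{so that}\qquad W'=(1-h^2)\,\theta\,(1-m).
$$
Then $W$ increases on $[t_1,\infty)$, from a negative value to $\infty$. Since $V/\theta=\tanh(hr/2)/h$, it vanishes at
$$
t_2=\frac1h\log\frac{1+h}{1-h}\ge2,\qquad\text{where}\qquad\theta(t_2)=\frac2{1-h^2}.
$$
(For $h=0$ read $t_2=2$.) For $r>t_2$ the number $\xi=\xi(r)<r$ is determined by $U(\xi)=W(r)$. We have
\begin{equation}\label{E:logE}
\frac{E'}E=\tanh r-m<1-m=\frac{W'}{(1-h^2)\theta(r)}=\frac{\theta(\xi)}{\theta(r)}\,\xi'\le\xi' .
\end{equation}
On the other hand $Z\le Z'$, because $Z(\xi)\le U'(\xi)\int_0^\xi\sinh t\,dt\le U'(\xi)\sinh\xi$. Hence $Z(\xi(r))/E(r)$ is increasing for $r>t_2$.

Let $t_3>t_2$ be the point where $W=0.9$. It now suffices to prove
\begin{equation}\label{E:t3}
E(t_3)<4-2h^2\qquad\text{and}\qquad E(t_3)<4Z(\xi(t_3)).
\end{equation}
Indeed, the first inequality shows that the number $r$ in the lemma exceeds $t_3$. The second then holds at $r$ as well.

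By \eqref{E:logE} we have $E'/E<W'/2$ for $r>t_2$, so $E(t_3)\le e^{0.45}E(t_2)$. Since $t_2\geq 2$,
$$
E(t_2)=\frac{1-h^2}2\cosh t_2\le\frac{1+e^{-4}}4\,(1-h^2)\,e^{t_2}.
$$
Expanding in powers of $s=h^2$ gives
$$
\log\bigl((1-h^2)e^{t_2}\bigr)=2-\sum_{k\ge1}\frac{s^k}{k(2k+1)}\le2-\frac s3-\frac{s^2}{10}.
$$
As $\frac12e^{0.45}\cosh2<2.96$, we obtain
\begin{equation}\label{E:Et3}
E(t_3)<2.96\,e^{-s/3-s^2/10}.
\end{equation}
The function $e^{-s/3-s^2/10}/(2-s)$ increases on $[0,1]$, since $1/(2-s)\ge1/2+s/4$. Its value at $s=1$ is $e^{-13/30}<0.65$. Thus $E(t_3)<1.93\,(2-s)$, which gives the first inequality in \eqref{E:t3}.

Finally $\sinh t\ge\theta(t)\ge\sqrt{2U(t)}$, and therefore
$$
4Z(\xi(t_3))\ge4\int_0^{0.9}\sqrt{2U}\,dU=\frac{8\sqrt2}3\,(0.9)^{3/2}>3.2 .
$$
Together with \eqref{E:Et3} this gives the second inequality in \eqref{E:t3}, and Lemma \ref{T:elem} is proved.

\end{document}
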